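\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\,\textup{d}}

\begin{document}

\title[On unit-area parallelograms]{On unit-area parallelograms in planar sets of large measure and in finite colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_\square(R)$ be the largest measure of a subset of $[0,R]^2$ in which no four points form a parallelogram of area $1$. We show that $R^{c}\lesssim M_\square(R)\lesssim R^{2-c}$ for an absolute constant $c>0$. The upper bound replaces the logarithmic saving of Bulj and Kova\v{c} for unit-area triangles by a power saving, and it does so for a larger configuration. The lower bound comes from number fields of large degree and shows that the growth really is polynomial.

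The upper bound is deduced from a theorem on the integer lattice. A subset of density $\delta$ in an $N\times N$ grid contains a parallelogram of area $T$ whenever $Q!$ divides $T$ and $N^2\geq QT$, where $Q=\delta^{-O(1)}$. Hence every coloring of a square of side $r^{O(1)}$ in $r$ colors, measurable or not, has a monochromatic parallelogram of area $1$. This answers a question of Erd\H{o}s and Graham with bounds of optimal shape. The main ingredient is an inverse theorem, with polynomial bounds, for the Gowers $U^2$ norm taken along lines.
\end{abstract}

\maketitle

\tableofcontents

%%%%%

\section{Introduction}

The notation used below is collected in Subsection~\ref{subsec:notation}.

\subsection{Sets with no unit-area parallelograms}
Our first result concerns the size of planar sets that avoid the vertices of a parallelogram of a given area.

\begin{theorem}\label{thm:main}
Let $M_\square(R)$ denote the supremum of $|A|$ over measurable sets $A\subseteq[0,R]^2$ that contain no quadruple
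\begin{equation}\label{eq:pattern}
x,\quad x+u,\quad x+v,\quad x+u+v
\end{equation}
with $|u\wedge v|=1$. There is an absolute constant $c>0$ such that, for $R\geq10$,
\begin{equation}\label{eq:main}
R^{c}\lesssim M_\square(R)\lesssim R^{2-c}.
\end{equation}
\end{theorem}

Write $M_\Delta(R)$ for the analogous quantity for triangles of area $1$. Erd\H{o}s \cite{Erd78} conjectured that $M_\Delta(R)$ is bounded, and Bulj and Kova\v{c} \cite[Thm.~2]{BK26} proved
\[ M_\Delta(R)\lesssim R^2\Bigl(\frac{\log\log R}{\log R}\Bigr)^{1/2}. \]
Any three vertices of a parallelogram of area $2$ span a triangle of area $1$, so Theorem~\ref{thm:main} gives $M_\Delta(R)\lesssim R^{2-c}$.

For parallelograms we have found no published upper bound better than the trivial one. The difficulty was identified by Kova\v{c} \cite[Sec.~1.3]{Kov26}. He used quadratic phases to construct finite measurable colorings that avoid all unit-area parallelograms with a side in one of finitely many given directions, and all those whose angles are bounded from below. Arguments that keep one side horizontal, which is how triangles are counted in \cite{Gra80,BK26}, must therefore fail.

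In the other direction, Erd\H{o}s \cite[p.~324]{Erd83} reported that he and Mauldin had a set of infinite measure with no unit-area parallelogram. Kova\v{c} \cite[Sec.~1.3]{Kov26} observed that the region under a hyperbola is such a set, which gives $M_\square(R)\gtrsim\log R$. In Section~\ref{sec:lower} we place a copy of this region in all but one of the real embeddings of a number field, and the gains multiply. The idea of amplifying a fixed gain through fields of bounded root discriminant is borrowed from the recent counterexamples to the unit distance conjecture, found by OpenAI (see \cite{ABG26}), and to the sum-product conjecture over the reals \cite{BSSZ26}.

The value of $c$ that we obtain is very small, and the two sides of \eqref{eq:main} remain far apart. We do not prove the conjecture of Erd\H{o}s on triangles. The lower bound shows that it cannot be reached by way of parallelograms.

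\subsection{Lattice sets and colorings}
Graham \cite{Gra80} proved that in every finite coloring of the plane some color class contains triangles of all areas. Erd\H{o}s and Graham \cite[p.~15]{EG80} then asked:

\begin{quote}
\emph{Is this also true for rectangles? Or perhaps parallelograms?}
\end{quote}

Kova\v{c} \cite{Kov26} showed that it fails for rectangles. The question for parallelograms is listed as open in \cite{Kov26} and, more recently, in \cite{HL26}. Graham also asked whether his theorem admits reasonable bounds; see the discussion of \cite[Prob.~1]{Kov26}. His density version of the theorem, as reconstructed in \cite[App.~B]{BK26}, uses Szemer\'edi's theorem for progressions of factorial length. Our second result, from which the upper bound in \eqref{eq:main} follows, treats parallelograms with polynomial parameters.

\begin{theorem}\label{thm:lattice}
There is an absolute constant $C$ with the following property. Let $0<\varepsilon\leq1/2$, and let $Q,T,N$ be positive integers such that
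\[ Q\geq\varepsilon^{-C},\qquad Q!\mid T,\qquad N^2\geq QT. \]
Then for every $A\subseteq[N]^2$ with $\delta N^2$ elements there are $u,v\in\Z^2$ with $u\wedge v=T$ such that the points \eqref{eq:pattern} lie in $A$ for at least $(\delta^4-\varepsilon)N^2$ values of $x$.
\end{theorem}

Taking $\varepsilon=\delta^4/2$ produces a parallelogram of area $T$ with $Q=\delta^{-O(1)}$. Both conditions on $T$ have the right shape. The sets $\{x:m\mid x_1\}$ show that $T$ has to be divisible by every $m\leq1/\delta$, and a smaller square shows that $N^2\gtrsim T/\delta$ is needed.

\begin{corollary}\label{cor:color}
For every $d\geq2$ there is a constant $C_d$ such that the following holds for all $r\geq2$.
\begin{itemize}
\item[(a)] If $R\geq r^{C_d}$, then every $r$-coloring of $[0,R]^d$ contains a parallelepiped of volume $1$ with monochromatic vertices.
\item[(b)] There is a positive integer $T\leq\exp(r^{C_d})$ such that every $r$-coloring of $[T]^d$ contains a parallelepiped of volume $T$ with monochromatic vertices.
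\item[(c)] In every $r$-coloring of $\R^d$, some color class contains the vertices of a parallelepiped of every positive volume.
\end{itemize}
\end{corollary}

No regularity of the colorings is assumed. Only the value of $C_d$ can be improved. In (a), giving small cubes different colors shows that $R\gtrsim r^{1/d}$ is necessary. In (b), coloring by the first coordinate modulo $m\leq r$ shows that $T\geq\operatorname{lcm}(1,\dots,r)=e^{(1+o(1))r}$. The same bounds follow for simplices of a prescribed volume. These simplices need not be axis-aligned, so we say nothing new about that stronger form of Graham's theorem or about the hyperbolic corners of \cite{BK26}.

The closest earlier results on the lattice concern simplices. Bj\"orklund and Fish \cite{BF24} showed that a set of positive upper Banach density in $\Z^d$ contains simplices of all volumes in some infinite arithmetic progression, and Fish and Skinner \cite{FS24} gave a quantitative version. We share with them the idea of averaging along lines in many directions.

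The proof of Theorem~\ref{thm:lattice} compares parallelograms of area $T$ with degenerate ones of area $0$, which are easy to count. Sliding one side along its own line does not change the area, so the difference of the two counts is controlled by a $U^2$ seminorm along lines. The new ingredient is Lemma~\ref{lm:inverse}: a function for which this seminorm is large in many directions correlates with a linear phase in two variables. The concatenation theorem of Tao and Ziegler \cite{TZ16} would lead to the $U^3$ norm, and thus to the very quadratic phases used by Kova\v{c}. We stay at the linear level by tilting one family of lines against another, which yields an overdetermined linear system for the frequencies along the lines. The two families have to live at different scales. We separate these scales by divisibility rather than by size, and this keeps $N^2/T$ polynomial. The use of frequency functions goes back to Gowers \cite{Gow98}, and the replacement of a function by a dual function follows Peluse and Prendiville \cite{PP24}.

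\subsection{Notation}\label{subsec:notation}
We write $Y\lesssim Z$, $Z\gtrsim Y$, or $Y=O(Z)$ if $|Y|$ is at most an absolute constant times $Z$. The Lebesgue measure of $A$ is $|A|$, and the Euclidean length of a vector $u$ is $|u|$. We put
\[ u\wedge v:=u_1v_2-u_2v_1,\qquad e(\theta):=e^{2\pi i\theta},\qquad [n]:=\{0,1,\dots,n-1\}, \]
and $\|\theta\|$ is the distance from $\theta$ to $\Z$.

The symbol $\E$ denotes an average. By $\E_{t\sim n}$ we mean the average over $t=t_1-t_2$, where $t_1,t_2$ are independent and uniform in $[n]$. Its weights $p_t=n^{-2}\max\{n-|t|,0\}$ satisfy
\begin{equation}\label{eq:fejer}
p_t\leq\frac1n,\qquad \sum_t|p_{t-m}-p_t|\leq\frac{2|m|}{n}.
\end{equation}
On a finite abelian group, inner products, $\textup{L}^2$ norms, and Fourier coefficients are taken with respect to the uniform probability measure. We write $S^hg(x):=g(x+h)$ and
\[ \cA_{z,n}:=\E_{t\in[n]}S^{tz}. \]
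These operators are commuting contractions on $\textup{L}^2$, and
\begin{equation}\label{eq:avg}
\cA_{z,mn}=\cA_{z,m}\,\cA_{mz,n},\qquad
\langle\cA_{z,n}g,\cA_{z,n}g'\rangle=\E_{t\sim n}\langle g,S^{tz}g'\rangle.
\end{equation}

%%%%%

\section{Proof of Theorem~\ref{thm:lattice}}\label{sec:lattice}

Let $C_0$ be a large absolute constant and let $J$ be the smallest power of $2$ with $J\geq\varepsilon^{-C_0}$. Implicit constants will not depend on $C_0$, so we may assume that $J$ is as large as they require. Put
\[ H=L:=J^2,\qquad B:=J^{400}. \]
If $C$ is large enough, then $Q\geq H^4B^2\geq(2L+3)B$. Consequently,
\begin{equation}\label{eq:div}
(B!)^{2L+3}\mid T
\end{equation}
and $N\geq H^2B^{L+2}$. Let $U$ be the smallest multiple of $B^L$ for which $P:=H^2U\geq N$. Then
\begin{equation}\label{eq:sizes}
N\leq P\leq(1+B^{-2})N,\qquad U\geq B^{L+2},\qquad U^2\geq B^2T.
\end{equation}
We regard $A$ as a subset of $X:=(\Z/P\Z)^2$ and let $f$ be its indicator function.

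For each \emph{level} $l\in\{1,\dots,L\}$ define
\[ U_l:=U/B^l,\qquad W_l:=B^l[U_l]^2. \]
The sets $W_l$ all fill the square $[0,U)^2$ and differ only in divisibility.

One side of our parallelograms will be $az$, where $z=B^ly\in W_l$ and $|a|<H$. Call the pair $(z,a)$ \emph{regular} if
\[ a\neq0,\qquad |z|\geq U/B,\qquad \nu:=\gcd(y_1,y_2)\leq B. \]
For uniform $z\in W_l$ and $a\sim H$, these conditions fail with probabilities $1/H$, $O(B^{-2})$, and $O(1/B)$, respectively. So $(z,a)$ is regular with probability $1-O(1/H)$.

For a regular pair, choose $y'\in\Z^2$ with $y\wedge y'=\nu$. By \eqref{eq:div}, the number $T':=T/(a\nu B^{2l-1})$ is an integer multiple of $B!$. Set
\begin{equation}\label{eq:v}
v(z,a):=B^{l-1}(T'y'+sy),
\end{equation}
where $s\in\Z$ is such that the component of $T'y'+sy$ along $y$ has length at most $|y|$. Then, by \eqref{eq:sizes},
\begin{equation}\label{eq:vprop}
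az\wedge v(z,a)=T,\qquad |v(z,a)|\leq\frac{|z|}{B}+\frac{T}{|az|}\leq\frac{3U}{B}.
\end{equation}
For all other pairs set $v(z,a):=0$.

Write $\cK_z:=\cA_{z/B,BH}$. The \emph{counting form} at level $l$ is
\[ \cN_l:=\E_{z\in W_l}\E_{a\sim H}\bigl\langle\cK_z(fS^{az}f),\,S^{v(z,a)}\cK_z(fS^{az}f)\bigr\rangle. \]
By \eqref{eq:avg}, it is the average of
\begin{equation}\label{eq:count}
\E_{x\in X}f(x)f(x+u)f(x+v)f(x+u+v),\qquad u=az,\quad v=v(z,a)+tz/B,
\end{equation}
over $z\in W_l$, $a\sim H$, and $t\sim BH$. Here $u\wedge v=T$ whenever $(z,a)$ is regular. We decompose
\begin{equation}\label{eq:decomp}
\cN_l=\cN_l^0+\cE_l(f),
\end{equation}
where the \emph{structured part} and the \emph{error part} are given by
\begin{align*}
\cN_l^0&:=\E_{z\in W_l}\E_{a\sim H}\bigl\|\cK_z(fS^{az}f)\bigr\|_2^2,\\
\cE_l(g)&:=\E_{z\in W_l}\E_{a\sim H}\bigl\langle\cK_z(gS^{az}f),\,(S^{v(z,a)}-I)\cK_z(fS^{az}f)\bigr\rangle.
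\end{align*}
The second entry of the last inner product takes values in $[-1,1]$. It follows that
\begin{equation}\label{eq:dual}
\cE_l(g)=\langle g,D_l\rangle\quad\text{for some function }D_l\colon X\to[-1,1].
\end{equation}

\subsection{The structured part}

\begin{lemma}\label{lm:structured}
For every level $l$ we have $\cN_l^0\geq(\E f)^4$.
\end{lemma}

\begin{proof}
The operator $\cK_z$ preserves means, so $\|\cK_z(fS^{az}f)\|_2\geq\langle f,S^{az}f\rangle$. Also,
\[ \E_{a\sim H}\langle f,S^{az}f\rangle=\|\cA_{z,H}f\|_2^2\geq(\E f)^2. \]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{The error part for uniform functions}

For $g\colon X\to\R$ define the $U^2$ seminorm along $z\in\Z^2$ by
\begin{align*}
\|g\|_{z,n}^4&:=\E_{a,b\sim n}\E_{x\in X}\,g(x)g(x+az)g(x+bz)g(x+(a+b)z)\\
&\phantom{:}=\E_{b\sim n}\bigl\|\cA_{z,n}(gS^{bz}g)\bigr\|_2^2.
\end{align*}

\begin{lemma}\label{lm:basic}
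Let $g,g'\colon X\to[-1,1]$ and $z\in\Z^2$.
\begin{itemize}
\item[(a)] We have $\E_{b\sim H}\|\cA_{z,H}(gS^{bz}g')\|_2^2\leq\|g\|_{z,H}^2$.
\item[(b)] If $JM$ divides $H$, then $\|g\|_{z,H}\leq\|g\|_{Jz,M}$.
\item[(c)] For every level $l$ we have $|\cE_l(g)|\leq\E_{z\in W_l}\|g\|_{z,H}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:avg}, the left-hand side in (a) equals
\[ \E_{a\sim H}\bigl\langle\cA_{z,H}(gS^{az}g),\cA_{z,H}(g'S^{az}g')\bigr\rangle\leq\E_{a\sim H}\|\cA_{z,H}(gS^{az}g)\|_2\leq\|g\|_{z,H}^2. \]
In (b), the operator $\cA_{z,H}$ is $\cA_{Jz,M}$ composed with a contraction. Using this twice, we get
\begin{align*}
\|g\|_{z,H}^4&\leq\E_{b\sim H}\|\cA_{Jz,M}(gS^{bz}g)\|_2^2\\
&=\E_{a\sim M}\|\cA_{z,H}(gS^{aJz}g)\|_2^2\leq\|g\|_{Jz,M}^4.
\end{align*}
Finally, $\cK_z=\cA_{z/B,B}\,\cA_{z,H}$, so $|\cE_l(g)|\leq\E_{z\in W_l}\E_{a\sim H}\|\cA_{z,H}(gS^{az}f)\|_2$. Thus (c) follows from (a).
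\end{proof}

Call $\phi\colon X\to\mathbb{C}$ a \emph{phase of level $l$} if $|\phi|=1$ and, for every $h\in B^l\Z^2$, the function $\phi\,\overline{S^h\phi}$ is invariant under $B^l\Z^2$. A function that is a unimodular multiple of a character on each coset of $B^lX$ has this property. A phase of level $l$ is also a phase of every higher level.

The next lemma is the main ingredient of the paper. It is proved in Appendix~\ref{sec:inverse}.

\begin{lemma}[Inverse theorem along lines]\label{lm:inverse}
There is an absolute constant $C_1$ with the following property. Let $0<\eta\leq1/2$ satisfy $J\geq\eta^{-C_1}$, let $\cL$ be a set of $J$ levels, and let $g\colon X\to[-1,1]$ satisfy
\[ \E_{l\in\cL}\E_{z\in W_l}\|g\|_{z,H}\geq\eta. \]
Then $|\langle g,\phi\rangle|\geq J^{-17}$ for some phase $\phi$ whose level belongs to $\cL$.
\end{lemma}

\subsection{The error part for phases}

We need a standard Diophantine fact (compare \cite[Lem.~3.2]{GT12}), whose proof we include for the sake of the constants.

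\begin{lemma}\label{lm:dioph}
Let $0<\kappa\leq1$, $0<\gamma\leq\kappa/4$, and $n\geq32/\kappa^2$. Suppose that $\alpha m$ modulo $1$ lies in a given arc of length $\gamma$ for at least $\kappa n$ values of $m\in[n]$. Then $|\alpha-r/q|\leq4\gamma/(\kappa n)$ for some integers $r$ and $1\leq q\leq8/\kappa$.
\end{lemma}

\begin{proof}
Dirichlet's theorem gives a reduced fraction $r/q$ with $q\leq n$ and $\theta:=|\alpha-r/q|\leq1/(qn)$. Among any $q$ consecutive values of $m$, at most $\gamma q+2$ hit the arc. Hence $\kappa n\leq2\gamma n+4n/q$, and so $q\leq8/\kappa$.

Suppose $\theta>0$. As $m$ runs through a residue class modulo $q$, the point $\alpha m$ moves in steps of length $q\theta$ and covers a distance of at most $1$. It therefore hits the arc at most $2(\gamma/(q\theta)+1)$ times. This gives $\kappa n\leq2\gamma/\theta+16/\kappa$, which implies the claim.
\end{proof}

\begin{lemma}\label{lm:phase}
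If $\phi$ is a phase of level $l-1$, then $|\cE_l(\phi)|\lesssim J^{-20}$.
\end{lemma}

\begin{proof}
Abbreviate $v=v(z,a)$. We have
\[ \phi\,S^{az}f=\bigl(\phi\,\overline{S^{az}\phi}\bigr)\,S^{az}(\phi f). \]
The first factor is unimodular and invariant under $B^{l-1}\Z^2$, a lattice that contains $z/B$ and $v$. Multiplication by it thus commutes with $\cK_z$ and $S^{-v}$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{align}
|\cE_l(\phi)|^2&\leq\E_{z,a}\bigl\|(S^{-v}-I)\cK_z(\phi f)\bigr\|_2^2\nonumber\\
&\leq\sup_{\xi\in\R^2}\E_{z,a}\,|e(\xi\cdot v)-1|^2\,\bigl|\E_{t\in[BH]}\,e(t\,\xi\cdot z/B)\bigr|^2.\label{eq:mult}
\end{align}
Put $\kappa:=B^{-1/10}=J^{-40}$. It suffices to show that the last average is $O(\kappa)$ for each $\xi$.

Write $\zeta:=B^{l-1}\xi$ and $z=B^ly$, so that $\xi\cdot z/B=\zeta\cdot y$. Let
\[ Y:=\{y\in[U_l]^2:\|\zeta\cdot y\|\leq\kappa^9\}. \]
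For $y\notin Y$, the average over $t$ in \eqref{eq:mult} has modulus at most $\kappa$. So we are done unless $Y$ has density at least $\kappa$ in $[U_l]^2$. In that case some row and some column of $Y$ have density at least $\kappa$. Since $U_l\geq B^2$, Lemma~\ref{lm:dioph} applies to both coordinates of $\zeta$ and gives
\[ \zeta=\frac rq+\beta,\qquad r\in\Z^2,\qquad 1\leq q\leq64\kappa^{-2},\qquad |\beta|\lesssim\frac{\kappa^8}{U_l}. \]
For $y\in Y$ we get $\|r\cdot y/q\|\lesssim\kappa^8$, which forces $q\mid r\cdot y$. If $(z,a)$ is regular, then also $q\mid T'$, because $q\leq B$. By \eqref{eq:v} and \eqref{eq:vprop}, the vector $v':=v/B^{l-1}$ then satisfies $q\mid r\cdot v'$ and $|v'|\leq3U_l$. Therefore
\[ \|\xi\cdot v\|=\|\zeta\cdot v'\|\leq|\beta||v'|\lesssim\kappa^8. \]
If $(z,a)$ is not regular, then $v=0$. So the elements of $Y$ also contribute $O(\kappa)$ to \eqref{eq:mult}.
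\end{proof}

\subsection{Proof completion}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
We claim that $\cE_l(f)\geq-\varepsilon$ for some level $l$. Suppose not. Split $\{1,\dots,L\}$ into consecutive blocks $\cL_1,\dots,\cL_J$ of $J$ levels each and, recalling \eqref{eq:dual}, put $G_j:=\E_{l\in\cL_j}D_l$. Then $\langle f,G_j\rangle<-\varepsilon$ for every $j$, so $\|\E_jG_j\|_2^2\geq\varepsilon^2$. The diagonal terms contribute at most $1/J\leq\varepsilon^2/2$ to this square. Hence there are $j<j'$ with $\langle G_{j'},G_j\rangle\geq\varepsilon^2/2$. By Lemma~\ref{lm:basic}(c),
\[ \frac{\varepsilon^2}{2}\leq\E_{l\in\cL_j}\cE_l(G_{j'})\leq\E_{l\in\cL_j}\E_{z\in W_l}\|G_{j'}\|_{z,H}. \]
If $C_0\geq3C_1$, then Lemma~\ref{lm:inverse} provides a phase $\phi$ with level in $\cL_j$ such that $|\langle\phi,G_{j'}\rangle|\geq J^{-17}$. But every level in $\cL_{j'}$ exceeds that of $\phi$, so Lemma~\ref{lm:phase} gives
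\[ \langle\phi,G_{j'}\rangle=\E_{l\in\cL_{j'}}\cE_l(\phi)=O(J^{-20}). \]
This contradiction proves the claim.

For the level just found, \eqref{eq:decomp} and Lemma~\ref{lm:structured} give $\cN_l\geq(\E f)^4-\varepsilon$. We have $\E f=\delta-O(B^{-2})$, and the pairs that are not regular contribute $O(1/H)$ to $\cN_l$. So there are $u,v\in\Z^2$ with $u\wedge v=T$ and $|u|,|v|\lesssim HU=P/H$ for which \eqref{eq:count} is at least $\delta^4-\varepsilon-O(1/H)$. Only $O(P^2/H)$ points $x\in[P]^2$ give a quadruple \eqref{eq:pattern} that leaves $[P]^2$. After discarding them, at least $(\delta^4-2\varepsilon)N^2$ quadruples remain in $A\subseteq\Z^2$. It remains to replace $\varepsilon$ by $\varepsilon/2$ and to double $C$.
\end{proof}

%%%%%

\section{Proofs of Corollary~\ref{cor:color} and of the upper bound in Theorem~\ref{thm:main}}

Both statements follow from the existence of a small finite test set.

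\begin{lemma}\label{lm:test}
For every $d\geq2$ there is a constant $C'_d$ with the following property. For $0<\delta\leq1/2$ there is an integer $4\leq Q\leq\delta^{-C'_d}$ such that, with $T:=(Q!)^{d-1}$ and $N:=\lceil\sqrt{QT}\,\rceil$, every subset of $[N]^2\times[Q]^{d-2}$ of density at least $\delta$ contains the vertices of a parallelepiped of volume $T$.

Consequently, there is a finite set $E\subseteq[0,Q]^d$ such that every subset of $E$ of density at least $\delta$ contains the vertices of a parallelepiped of volume $1$.
\end{lemma}

\begin{proof}
Put $\delta':=(\delta/4)^{2^{d-2}}$ and $\varepsilon:=(\delta')^4/2$. Let $Q:=\lceil\varepsilon^{-C}\rceil$, with $C\geq1$ as in Theorem~\ref{thm:lattice}.

Suppose that a subset $A$ of the box has density at least $\beta\geq2/Q$, and let $j\geq3$. By convexity, a line of the box in direction $e_j$ contains on average at least $\beta^2Q^2/4$ pairs of points of $A$. So $A\cap(A-t_je_j)$ has density at least $\beta^2/4$ for some $1\leq t_j<Q$. We apply this successively for $j=3,\dots,d$ and end with a set of density at least $\delta'$. One of its slices in the first two coordinates has density at least $\delta'$ in $[N]^2$. The number $T/(t_3\cdots t_d)$ is a multiple of $Q!$, so Theorem~\ref{thm:lattice} finds a parallelogram of that area in the slice. Together with the edges $t_je_j$, it spans the required parallelepiped.

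To obtain $E$, scale the first two coordinates by $T^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:color}]
Use Lemma~\ref{lm:test} with $\delta=1/r$. Parts (a) and (b) follow by taking the most frequent color, since $N,Q\leq T\leq\exp(dQ^2)$.

For (c), suppose that each color $i$ misses some volume $V_i$. Choose $x_1,\dots,x_r$ independently and uniformly from $E$. The point $\sum_jV_j^{1/d}x_j$ has some color $i$ with probability at least $1/r$. Fixing the points $x_j$ with $j\neq i$ suitably, we find a translate of $V_i^{1/d}E$ in which color $i$ has density at least $1/r$. That color then contains a parallelepiped of volume $V_i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $A\subseteq[0,R]^2$ have measure $4\delta R^2>0$ and contain no parallelogram of area $1$. If $R\geq\delta^{-C'_2}$, then the set $E$ from Lemma~\ref{lm:test} lies in $[0,R]^2$. The average over $x\in[-R,R]^2$ of the density of $A$ in $x+E$ then equals $\delta$. So this density is at least $\delta$ for some $x$, contrary to Lemma~\ref{lm:test}. Hence $\delta<R^{-1/C'_2}$.
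\end{proof}

%%%%%

\section{Proof of the lower bound in Theorem~\ref{thm:main}}\label{sec:lower}

We use the following consequence of the theorem of Golod and Shafarevich \cite{GS64}; see also \cite{Roq67}.

\begin{quote}
\emph{There is a constant $\Delta>1$ such that, for every $n\in\{2,4,8,\dots\}$, some totally real number field of degree $n$ has discriminant at most $\Delta^n$.}
\end{quote}

Indeed, a real quadratic field with sufficiently many ramified primes has an infinite $2$-class field tower. The tower is unramified at all places and has subfields of all these degrees.

Put $R_0:=e^{4\Delta}$ and
\[ \Omega:=\{(x,y)\in(0,R_0]^2:xy\leq1\},\qquad\text{so that }|\Omega|=1+2\log R_0>8\Delta. \]
The next lemma is Kova\v{c}'s observation from \cite{Kov26}, with a different constant.

\begin{lemma}\label{lm:hyperbola}
If the points \eqref{eq:pattern} lie in a translate of $\Omega$, then $|u\wedge v|\leq4$.
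\end{lemma}

\begin{proof}
We may assume that they lie in $\Omega$. Let $(a,b)$ be the sum of two opposite vertices. The parallelogram is contained in $[0,a]\times[0,b]$, so we are done if $ab\leq4$.

Suppose $ab>4$. On each diagonal, one endpoint has $x\geq a/2$, and hence $y\leq2/a<b/2$. The other endpoint has $y>b/2$, and hence $x\leq2/b$. The two vertices of the first kind are adjacent, say along the side $u$, and the opposite side joins the two vertices of the second kind. Thus $|u_2|\leq2/a$ and $|u_1|\leq2/b$, while $|v_1|\leq a$ and $|v_2|\leq b$. This gives $|u\wedge v|\leq4$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Take a field $K\subseteq\R$ as above, of degree $n=m+1$ and with ring of integers $\mathcal{O}$. Put
\[ \rho:=\frac{(2R_0)^{-m}}{10},\qquad \ell:=\frac{4^{-m}}{20\rho}=\frac12\Bigl(\frac{R_0}{2}\Bigr)^m. \]
The $n$ real embeddings map $\mathcal{O}^2$ onto a lattice in $(\R^2)^n$ whose covolume is the discriminant of $K$. By averaging, some translate of $[0,\ell]^2\times\Omega^m$ contains at least $\ell^2|\Omega|^m\Delta^{-n}$ lattice points. Let $Z\subseteq\mathcal{O}^2\subseteq\R^2$ be the set of these points, seen in the first embedding, and define
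\[ A:=Z+[0,\rho]^2. \]

The norm of a nonzero algebraic integer has modulus at least $1$. So a nonzero $\alpha\in\mathcal{O}$ whose other $m$ conjugates have modulus at most $Y$ satisfies $|\alpha|\geq Y^{-m}$. We use this three times.
\begin{itemize}
\item Two distinct points of $Z$ differ by at least $R_0^{-m}>\rho$ in some coordinate. The small squares that make up $A$ are therefore disjoint.
\item Let $a_1,\dots,a_4\in A$ satisfy $a_1+a_4=a_2+a_3$, and let $z_i\in Z$ be such that $a_i\in z_i+[0,\rho]^2$. The coordinates of $z_1+z_4-z_2-z_3$ have modulus at most $2\rho<(2R_0)^{-m}$, and their other conjugates have modulus at most $2R_0$. So they vanish, and the points $z_i$ form a possibly degenerate parallelogram in every embedding.
\item By Lemma~\ref{lm:hyperbola}, the other conjugates of $\alpha:=(z_2-z_1)\wedge(z_3-z_1)$ have modulus at most $4$. Thus $\alpha=0$ or $|\alpha|\geq4^{-m}$.
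\end{itemize}
The number $(a_2-a_1)\wedge(a_3-a_1)$ differs from $\alpha$ by at most
\[ 4\ell\rho+2\rho^2\leq6\ell\rho<\tfrac12\cdot4^{-m}. \]
Hence $A$ contains no parallelogram of area $4^{-m}/2$.

Now dilate $A$ by the factor $2^{m+1/2}$. The new set contains no parallelogram of area $1$, and it fits in a square of side $2^{m+1/2}(\ell+\rho)\leq R_0^n$. Its measure is at least
\[ 2\cdot4^m\rho^2\ell^2|\Omega|^m\Delta^{-n}=\frac{1}{200\Delta}\Bigl(\frac{|\Omega|}{4\Delta}\Bigr)^m\gtrsim2^n. \]
For $R\geq R_0^2$, let $n$ be the largest power of $2$ with $R_0^n\leq R$. Then $n\geq(\log R)/(8\Delta)$, which gives $M_\square(R)\gtrsim R^{(\log2)/(8\Delta)}$. For smaller $R$ the bound is trivial.
\end{proof}

%%%%%

\appendix

\section{Proof of the inverse theorem along lines}\label{sec:inverse}

We prove Lemma~\ref{lm:inverse}. Put $\eta_1:=(\eta^8/2)^4$. Let $M$ be the smallest power of $2$ with $M\geq C_2\eta_1^{-2}$, where $C_2$ is a large absolute constant, and let $\Lambda:=M^{20}$. If $C_1$ is large enough, then $J\geq M^{21}$.

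\medskip
\emph{Step 1: Two levels.}
For $z\in\Z^2$ define the dual function
\[ F_z(x):=\E_{a,b\sim H}\,g(x+az)g(x+bz)g(x+(a+b)z). \]
Then $|F_z|\leq1$ and $\langle g,F_z\rangle=\|g\|_{z,H}^4$. For any $F\colon X\to[-1,1]$, Lemma~\ref{lm:basic}(a) gives
\begin{equation}\label{eq:anti}
\langle F,F_z\rangle=\E_{b\sim H}\bigl\langle\cA_{z,H}(FS^{bz}g),\cA_{z,H}(gS^{bz}g)\bigr\rangle\leq\|F\|_{z,H}.
\end{equation}
By the hypothesis and H\"older's inequality, the function $\E_{l\in\cL}\E_{z\in W_l}F_z$ has inner product at least $\eta^4$ with $g$. So its squared $\textup{L}^2$ norm is at least $\eta^8$. Pairs of equal levels contribute at most $1/J\leq\eta^8/2$ to it. Hence there are levels $l'<l$ in $\cL$ with
\[ \E_{z\in W_l}\E_{z'\in W_{l'}}\langle F_z,F_{z'}\rangle\geq\eta^8/2. \]
By \eqref{eq:anti}, Lemma~\ref{lm:basic}(b), and H\"older's inequality,
\[ \E_{z\in W_l}\E_{w\in JW_{l'}}\|F_z\|_{w,M}^4\geq\eta_1. \]
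From now on $x$, $z$, and $w$ range over $X$, $W_l$, and $JW_{l'}$, respectively.

The set $JW_{l'}$ is a square of side $JU$ in the lattice $JB^{l'}\Z^2$. This lattice contains $z$, because $J\mid B$, and $|z|\leq2U$. So replacing $w$ by $w+\lambda z$ with $\lambda\in[\Lambda]$ changes the last average by $O(\Lambda/J)=O(1/M)$. We may also replace $x$ by $x+mz$ at no cost. This gives
\begin{equation}\label{eq:tilt}
\eta_1\leq\E_{x,z,w}\E_{h,k\sim M}\E_{m,\lambda\in[\Lambda]}\prod_{n=0,h,k,h+k}F_z\bigl(x+nw+(m+n\lambda)z\bigr)+O\Bigl(\frac1M\Bigr).
\end{equation}
The pairs $(h,k)$ for which $0,h,k,h+k$ are not distinct contribute $O(1/M)$, and we discard them. Note that $|m+n\lambda|\leq3M\Lambda\leq3J$.

\medskip
\emph{Step 2: Frequencies along the lines.}
Let $p_a$ be the weights of $\E_{a\sim H}$. For $y\in X$ and $\theta\in\R/\Z$ put
\[ \gamma_y(\theta):=\sum_ap_a\,g(y+az)e(-a\theta),\qquad \beta_y(\theta):=\sum_{|c|\leq3H}g(y+cz)e(c\theta), \]
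and define the measure
\[ \textup{d}\rho_{y,z}(\theta):=H|\gamma_y(\theta)|^2\dd\theta. \]
Its total mass is at most $H\sum_ap_a^2\leq1$. For $|m|\leq3J$ we use \eqref{eq:fejer} to write
\begin{align*}
F_z(y+mz)&=\sum_{a,b}p_{a-m}p_{b-m}\,g(y+az)g(y+bz)g(y+(a+b-m)z)\\
&=\int_{\R/\Z}\beta_y(\theta)\gamma_y(\theta)^2e(m\theta)\dd\theta+O(1/J).
\end{align*}
Since $|\beta_y|\leq7H$, the measure $|\beta_y\gamma_y^2|\dd\theta$ is at most $7\rho_{y,z}$.

Given $x,z,w$, choose independent random frequencies $\theta_n$ for $|n|<2M$, where $\theta_n$ has law $\rho_{x+nw,z}$. With the remaining probability, $\theta_n$ is left undefined. Call a pair $(h,k)$ with $|h|,|k|<M$ \emph{good} if the indices $0,h,k,h+k$ are distinct, their four frequencies are defined, and
\begin{equation}\label{eq:good}
\begin{aligned}
\|\theta_0-\theta_h-\theta_k+\theta_{h+k}\|&\leq M^{-10},\\
\|(h+k)\theta_{h+k}-h\theta_h-k\theta_k\|&\leq M^{-10}.
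\end{aligned}
\end{equation}
We insert the integral representation into \eqref{eq:tilt}. As $F_z$ is real, we may use its complex conjugate for $n=h$ and $n=k$. The averages over $m$ and $\lambda$ become geometric sums, whose frequencies are the two expressions in \eqref{eq:good}. If one of the two inequalities fails, the corresponding average is $O(M^{-10})$. The weights of $h$ and $k$ are at most $1/M$, so we obtain
\[ \eta_1\lesssim M^{-2}\,\E\,\#\{\text{good pairs}\}+\frac1M. \]
The last term can be absorbed if $C_2$ is large. There are at most $4M^2$ pairs in total. Therefore, with probability $\gtrsim\eta_1$, the number of good pairs is
\[ \gtrsim\eta_1M^2\geq C_2^{1/2}M^{3/2}. \]

\medskip
\emph{Step 3: Solving for the frequencies.}
Write $\alpha_n:=\theta_n-\theta_0$. For a good pair $(h,k)$ put $n=h+k$, and subtract $k$ times the first expression in \eqref{eq:good} from the second. This eliminates $\theta_k$ and shows that
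\[ \omega(h,n):=h\alpha_n-(2h-n)\alpha_h\quad\text{satisfies}\quad\|\omega(h,n)\|\leq M^{-9}. \]
Regard these pairs $(h,n)$ as the edges of a bipartite graph with $O(M)$ vertices. A graph of this order with no $4$-cycle has $O(M^{3/2})$ edges \cite{KST54}. So, if $C_2$ is large, then with probability $\gtrsim\eta_1$ there are $h\neq h'$ and $n\neq n'$ that form a $4$-cycle. A direct computation gives
\begin{multline*}
(2h'-n')\bigl(h'\omega(h,n)-h\omega(h',n)\bigr)-(2h'-n)\bigl(h'\omega(h,n')-h\omega(h',n')\bigr)\\
=-2h'(h-h')(n-n')\,\alpha_h.
\end{multline*}
Since $h'\neq0$, it follows that $\|q\alpha_h\|\lesssim M^{-7}$ for an integer $q$ with $0<|q|\lesssim M^3$.

There are $O(M^4)$ choices of $(h,q)$, and $\eta_1\geq M^{-1/2}$. Hence we can fix nonzero integers $h$ and $q$, with $|h|<M$ and $|q|\lesssim M^3$, such that
\begin{equation}\label{eq:collision}
\E_{x,z,w}\,(\rho_{x,z}\times\rho_{x+hw,z})\bigl\{(\theta,\theta'):\|q(\theta-\theta')\|\lesssim M^{-7}\bigr\}\gtrsim M^{-5}.
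\end{equation}

\medskip
\emph{Step 4: A two-dimensional average.}
For $s\in\Z$ we compute
\begin{equation}\label{eq:rhohat}
\widehat\rho_{x,z}(s):=\int e(s\theta)\dd\rho_{x,z}(\theta)=\sum_aHp_ap_{a+s}\,(gS^{sz}g)(x+az).
\end{equation}
The weights $Hp_ap_{a+s}$ are nonnegative, and their sum is at most $1$.

The kernel $\E_{r\sim M^6}e(r\theta)$ is nonnegative everywhere, and it is at least $1/2$ when $\|\theta\|\lesssim M^{-7}$. So \eqref{eq:collision} implies
\[ \E_{r\sim M^6}\E_{x,z,w}\,\widehat\rho_{x,z}(rq)\,\widehat\rho_{x+hw,z}(rq)\gtrsim M^{-5}. \]
The term $r=0$ contributes at most $M^{-6}$. We can thus fix $s=rq$, with $0<|s|\leq J$, for which the inner average is $\gtrsim M^{-5}$. By \eqref{eq:rhohat} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:box}
\E_z\bigl\|\E_wS^{hw}(gS^{sz}g)\bigr\|_2^2\gtrsim M^{-10}.
\end{equation}
The set $JW_{l'}$ is a disjoint union of translates of $B^l[JU_l]^2$. By the triangle inequality, \eqref{eq:box} remains true when $w$ ranges over $B^l[JU_l]^2$ instead.

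\medskip
\emph{Step 5: A large Fourier coefficient.}
All shifts in \eqref{eq:box} now preserve the cosets of $B^lX$. Identify such a coset $Y$ with the group $G:=(\Z/H^2U_l\Z)^2$, and let $g_Y$ be the restriction of $g$ to it. In $G$, the shifts $sz$ and $hw$ are uniformly distributed on $s[U_l]^2$ and $h[JU_l]^2$. There are no repetitions, because $|s|,|h|J\leq H^2$. So both distributions have density at most $H^4$ with respect to the uniform measure on $G$.

Let $\mu$ be the distribution of $hw$, so that $\sum_\xi|\widehat\mu(\xi)|^2\leq H^4$. The left-hand side of \eqref{eq:box}, computed on $Y$, is at most
\begin{align*}
H^4\sum_\xi|\widehat\mu(\xi)|^2\,\E_{t\in G}\bigl|\widehat{g_YS^tg_Y}(\xi)\bigr|^2
&=H^4\sum_\xi|\widehat\mu(\xi)|^2\sum_\zeta|\widehat{g_Y}(\zeta)|^2|\widehat{g_Y}(\xi-\zeta)|^2\\
&\leq H^8\|\widehat{g_Y}\|_\infty^2\leq H^8\|\widehat{g_Y}\|_\infty.
\end{align*}
Averaging over the cosets gives $\E_Y\|\widehat{g_Y}\|_\infty\gtrsim M^{-10}J^{-16}$, and so $\E_Y\|\widehat{g_Y}\|_\infty\geq J^{-17}$.

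On each coset, let $\phi$ be a character at which $|\widehat{g_Y}|$ is largest, multiplied by a unimodular constant that makes its inner product with $g_Y$ nonnegative. Then $\phi$ is a phase of level $l$, and
\[ \langle g,\phi\rangle=\E_Y\|\widehat{g_Y}\|_\infty\geq J^{-17}. \]
This proves Lemma~\ref{lm:inverse}.\qed

%%%%%

\end{document}
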